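\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\BB{\mathbb B}
\def\DD{\mathbb D}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\cX{\mathcal X}
\def\fa{\mathfrak a}
\def\fe{\mathfrak e}
\let\pa=\partial
\let\eps=\varepsilon
\def\dis{\mathrm{dis}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Implosion without exceptional exponents]{Blow-up of the compressible Euler and Navier-Stokes equations without exceptional exponents}
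\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $d\ge2$ and for every adiabatic exponent $\gamma>1$, the isentropic compressible Euler equations have a sequence of smooth, radial, self-similar imploding solutions whose speeds tend to the critical speed of Merle, Rapha\"el, Rodnianski and Szeftel. We determine all such solutions near this speed and show that there are none at or above it. The proof uses no non-degeneracy condition and no numerical computation. We deduce that the compressible Navier-Stokes equations blow up from smooth data without vacuum for every $1<\gamma<1+2/\sqrt3$ in dimension three, and for every $\gamma>1$ in dimensions $d\ge4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the isentropic compressible fluid equations
\begin{equation}\label{CNS}
\begin{cases}
\rho\pa_t\mathbf u+\rho\,\mathbf u\cdot\nabla\mathbf u+\frac1\gamma\nabla(\rho^\gamma)=\cA\mathbf u:=\nu_1\Delta\mathbf u+(\nu_1+\nu_2)\nabla\dive\mathbf u,\\
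\pa_t\rho+\dive(\rho\mathbf u)=0,
\end{cases}
\end{equation}
for a density $\rho(t,y)>0$ and a velocity $\mathbf u(t,y)$. Here $y\in\Omega=\R^d$ or $\T^d=\R^d/\Z^d$, $d\ge2$ and $\gamma>1$. The Euler equations are the case $\nu_1=\nu_2=0$. For the Navier-Stokes equations we assume $\nu_1>0$ and $2\nu_1+\nu_2>0$. We write $\ell=2/(\gamma-1)$.

\subsection{Historical background}

\subsubsection{Compressible Euler}
Smooth solutions exist for a short time \cite{Kato,Majda} and may then break down \cite{Sideris}. In an implosion, the density and the velocity themselves become unbounded. The self-similar implosions of Guderley \cite{Gud} contain a shock. Smooth ones were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1}, for a sequence of speeds tending to a critical value. Their theorem requires $\ell\ne d$, a further restriction on $\ell$ in higher dimensions, and the non-vanishing of a series $S_\infty(d,\ell)$. For $d=2,3$, analyticity in $\ell$ and numerical evaluation at sample points show that $S_\infty$ has at most countably many zeros. These possible zeros have not been located, and \cite{MRRS1} leaves open whether the condition $S_\infty\neq0$ is needed.

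Two exponents have since been treated individually, both for $d=3$ and with the aid of a computer: $\gamma=7/5$ by Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCLGS}, and the degenerate value $\gamma=5/3$ by Shao, Wang, Wei and Zhang \cite{SWWZ}. The paper \cite{BCLGS} also gives one profile for each $\gamma>1$, with a speed away from the critical one. We refer to \cite{CCSV,Chen} for vorticity blow-up, to \cite{CRS} for instability to shocks, and to \cite{CSV} for non-isentropic implosions.

\subsubsection{Compressible Navier-Stokes}
If the speed of an Euler implosion is large enough, viscosity is a lower order effect near the singularity. This idea gave blow-up in dimension three for $1<\gamma<1+2/\sqrt3$ outside an exceptional set \cite{MRRS2}, for $\gamma=7/5$ \cite{BCLGS}, and for $\gamma=5/3$ \cite{SWWZ}. Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CLGSSS} proved a general three-dimensional theorem, without symmetry, which turns a globally repulsive profile into a blow-up solution. Density-dependent viscosity is treated in \cite{CLZ} and heat conduction in \cite{GH}. These works take the profiles as an input, and the exceptional set is still present in the recent paper \cite{GH}.

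\subsubsection{Unfoldings of saddle-nodes}
At the critical speed, the sonic point of the profile equation collides with a saddle. The holomorphic theory of such collisions is developed in \cite{MRR,RT} and surveyed in \cite{Rou}. From it we borrow the use of a complex time and of wide sectors in the parameter, and the idea of measuring a mismatch between invariant curves. Kristiansen and Szmolyan \cite{KS} describe how the analytic invariant curve oscillates when the limiting center manifold is not analytic, a hypothesis of the same nature as $S_\infty\ne0$. We make no such hypothesis.

\subsection{Main results}
For $T>0$ and a speed $r>1$, put $s=-\frac1r\ln(T-t)$, $z=e^sy$, and
\[
\mathbf u=r^{-1}e^{(r-1)s}\mathbf U(s,z),\qquad \ell\rho^{1/\ell}=r^{-1}e^{(r-1)s}S(s,z).
\]
Then \eqref{CNS} becomes
\begin{equation}\label{SS}
\begin{cases}
\pa_s\mathbf U+(r-1)\mathbf U+(z+\mathbf U)\cdot\nabla\mathbf U+\frac1\ell S\nabla S=C_\dis e^{-\delta_\dis s}S^{-\ell}\cA\mathbf U,\\
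\pa_sS+(r-1)S+(z+\mathbf U)\cdot\nabla S+\frac1\ell S\dive\mathbf U=0,
\end{cases}
\end{equation}
with $C_\dis=r^{1+\ell}\ell^\ell$ and $\delta_\dis=(\ell+1)(r-1)-1$. A \emph{profile} is a stationary $C^\infty$ solution on $\R^d$ of \eqref{SS} with $\cA=0$, of the form
\[
\mathbf U_E=U_E(Z)\,z/Z,\qquad S_E=S_E(Z)>0,\qquad Z=|z|,
\]
such that $|U_E|+S_E=o(Z)$ as $Z\to\infty$. The scaling $(\mathbf U_E,S_E)\mapsto\lambda^{-1}(\mathbf U_E,S_E)(\lambda\,\cdot)$ preserves profiles. The critical speed is
\begin{equation}\label{rc}
r_c=\begin{cases}r^*,&\ell\le d,\\ r_+,&\ell\ge d,\end{cases}\qquad r^*=\frac{d+\ell}{\ell+\sqrt d},\qquad r_+=1+\frac{d-1}{(1+\sqrt\ell)^2}.
\end{equation}
For $1<r<r_c$, let $R(r)>1$ be the ratio of the eigenvalues at the sonic point; see \eqref{R}. It tends to infinity as $r\uparrow r_c$.

\begin{theorem}\label{Main}
Let $d\ge2$ and $\gamma>1$.
\begin{enumerate}[(i)]
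\item There is no profile with speed $r\ge r_c$.
\item There is $r_0<r_c$ such that the speeds in $(r_0,r_c)$ which admit a profile form an infinite increasing sequence $\{r_n\}$, with
\[
r_n\to r_c,\qquad R(r_{n+1})-R(r_n)\to2.
\]
For each $r_n$ the profile is real analytic and unique up to scaling.
\item After scaling, each of these profiles satisfies
\begin{gather}
S_E\gtrsim\langle z\rangle^{1-r},\qquad|\nabla^j\mathbf U_E|+|\nabla^jS_E|\lesssim_j\langle z\rangle^{1-r-j}\quad(j\ge0),\label{decay}\\
1+\min\{\pa_ZU_E,\,U_E/Z\}-\tfrac1\ell|\pa_ZS_E|>0\quad\text{for }0\le Z\le1,\label{repuls}\\
Z+U_E-\tfrac1\ell S_E>0\quad\text{for }Z>1.\label{outgoing}
\end{gather}
\item If $d=3$ and $5/3\le\gamma\le3$, the left side of \eqref{repuls} has a positive lower bound on $[0,\infty)$.
\end{enumerate}
\end{theorem}

The stability theorem of \cite{CLGSSS} is three-dimensional and assumes \eqref{repuls} for all $Z$. We show that the properties in (iii) are enough, in any dimension.

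\begin{theorem}\label{Stab}
Let $(\mathbf U_E,S_E)$ be a profile satisfying \eqref{decay}--\eqref{outgoing}. In the Navier-Stokes case assume $\delta_\dis>0$. Then for every small $T>0$ there are data with $(\mathbf u_0,\rho_0-1)\in C_c^\infty(\Omega)$ such that the solution of \eqref{CNS} is smooth on $[0,T)$, its density has a positive lower bound on $[0,T)\times\Omega$, and, locally uniformly in $z\in\R^d$,
\begin{equation}\label{asymp}
\begin{aligned}
\lim_{t\uparrow T}r(T-t)^{1-\frac1r}\mathbf u\big(t,(T-t)^{\frac1r}z\big)&=\mathbf U_E(z),\\
\lim_{t\uparrow T}\big(\ell r(T-t)^{1-\frac1r}\big)^\ell\rho\big(t,(T-t)^{\frac1r}z\big)&=S_E(z)^\ell.
\end{aligned}
\end{equation}
Such data form a set of finite codimension, in the sense of Subsection \ref{Sub.end}.
\end{theorem}

The condition $\delta_\dis>0$ holds for $r$ near $r_c$ exactly when $(\ell+1)(r_c-1)>1$. For $\ell\le d$ this reads $\ell(d-\sqrt d-1)>2\sqrt d-d$, and for $\ell\ge d$ it reads $(d-1)(\ell+1)>(1+\sqrt\ell)^2$. It fails for $d=2$, is equivalent to $\ell>\sqrt3$ for $d=3$, and always holds for $d\ge4$. The two theorems therefore give the following.

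\begin{corollary}\label{Cor}
Assume that $d=3$ and $1<\gamma<1+2/\sqrt3$, or that $d\ge4$ and $\gamma>1$. For every large $n$, the Navier-Stokes equations \eqref{CNS} on $\R^d$ and on $\T^d$ have smooth solutions without vacuum that blow up in finite time as in \eqref{asymp}, with $r=r_n$. For the Euler equations the same is true for all $d\ge2$ and $\gamma>1$.
\end{corollary}

We add some comments.
\begin{enumerate}[1.]
\item For $d=3$ and $\gamma=5/3$, Theorem \ref{Main} contains the main theorem of \cite{SWWZ}, and does not use the numerical claim made there. In general it shows that the conclusion of \cite{MRRS1} holds whether or not $S_\infty$ vanishes. It does not decide whether $S_\infty$ has zeros.
\item By Theorem \ref{Main}(i), the pairs $(d,\gamma)$ in Corollary \ref{Cor} are exactly those for which a profile with $\delta_\dis>0$ exists. We do not settle blow-up for the Navier-Stokes equations when $d=2$, or when $d=3$ and $\gamma\ge1+2/\sqrt3$. Those cases need a different mechanism.
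\item The proof gives $r_c-r_n\sim c/n$ for $\ell\le d$ and $r_c-r_n\sim c/n^2$ for $\ell>d$, with $c=c(d,\ell)>0$. It gives no explicit value of $r_0$.
\item The proof of Theorem \ref{Stab} follows the scheme of \cite{MRRS2,BCLGS,CLGSSS}. The replacement of exterior repulsivity by a decreasing weight and \eqref{outgoing} is due, for the Euler equations, to Chen, Cialdea, Shkoller and Vicol \cite{CCSV}; see also \cite{Chen}.
\end{enumerate}

Throughout, $k=d-1$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ when both $a\lesssim b$ and $b\lesssim a$. We use the theorem of Briot and Bouquet \cite[Chapter 11]{Hille}: if $F$ is holomorphic, $F(0,Y_0)=0$, and $F_Y(0,Y_0)$ is not a positive integer, then $\omega Y_\omega=F(\omega,Y)$ has a unique holomorphic solution with $Y(0)=Y_0$, and this solution depends holomorphically on parameters.

\section{The autonomous ODE system and sketch of the proof}\label{Sec.ODE}

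\subsection{The autonomous ODE system}
Let $x=\ln Z$, let a prime denote $d/dx$, and set
\[
v=1+\frac{U_E}Z,\qquad\sigma=\frac{S_E}{\ell Z},\qquad\Lambda=\frac{\ell Z\pa_ZS_E}{S_E},\qquad\kappa=d-\ell(r-1).
\]
The variable $w$ of \cite{MRRS1,SWWZ} is $1-v$. The profile equations are equivalent to
\begin{equation}\label{ODE}
v'=\kappa-dv-v\Lambda,\qquad\sigma'=\sigma(\Lambda/\ell-1),\qquad(\sigma^2-v^2)\Lambda=B(v),
\end{equation}
where
\[
B(v)=(1-v)(r-1+v)-v(\kappa-dv)=(r-1)(1-v+\ell v)-kv(1-v).
\]
A profile satisfies $(v,\sigma)\to(1,0)$ as $x\to+\infty$. We put $v_5=\kappa/(d+\ell)$ and $v_6=\kappa/d$. The indices refer to the points $P_j$ in the phase portrait of \cite{MRRS1}, where most of the facts in this subsection and the next can be found in other variables.

\begin{lemma}\label{Lem.pos}
If $r>r_+$, then $B>0$ on $[0,1]$. If $1<r\le r_+$, then $B=k(v-v_2)(v-v_3)$ with $0<v_3\le v_2<v_6<1$, and $(v_2-v_3)^2$ vanishes only at $r_+$, to first order. We have $r^*\le r_+$, and $v_5<v_2$ for $r<r_c$. Moreover:
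\begin{enumerate}[(a)]
\item if $\ell<d$, then $v_2-v_5$ has a simple zero at $r^*<r_+$, and $v_2\le v_5$ for $r^*\le r\le r_+$;
\item if $\ell>d$, then $r^*<r_+$ and $v_5<v_3$ for $r^*<r\le r_+$;
\item if $\ell=d$, then $v_5=(v_2+v_3)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0<v<1$, $B$ has the sign of $r-1-k\big(\frac1v+\frac\ell{1-v}\big)^{-1}$. The subtracted function vanishes at both ends and has one critical point, $v=1/(1+\sqrt\ell)$, where it equals $r_+-1$. The discriminant of $B$ is the product of the two factors $k-(1\pm\sqrt\ell)^2(r-1)$. Since $B(v_6)=(1-v_6)(r-1+v_6)>0$ and $v_6\to1$ as $r\downarrow1$, continuity gives $v_6>v_2$.

With $\sigma_5=\sqrt d\,r/(d+\ell)$ we have $B(v_5)=\ell(\sigma_5^2-v_5^2)$ and $\sigma_5-v_5=r/r^*-1$. So $v_3<v_5<v_2$ for $r<r^*$, and $v_5\notin[v_3,v_2]$ for $r^*<r\le r_+$. At $r^*$, the root $v_5=\sqrt d/(\ell+\sqrt d)$ is larger than, equal to, or smaller than $1/(1+\sqrt\ell)$ according as $\ell<d$, $\ell=d$ or $\ell>d$. This gives (a) and (b). For $\ell=d$ one has $v_2+v_3=2-r=2v_5$.
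\end{proof}

Define
\[
J=-\frac{v'}v=\Lambda+d-\frac\kappa v,\qquad g=-\frac{\sigma'}\sigma=1-\frac\Lambda\ell,\qquad N=J+\ell g=(\ell+d)\Big(1-\frac{v_5}v\Big).
\]
Where $B\neq0$ we have $\sigma^2=v^2+B/\Lambda$. Differentiating this identity turns \eqref{ODE} into
\begin{equation}\label{planar}
v'=-vJ,\qquad B\Lambda'=\Lambda\big[2(v^2\Lambda+B)g-vJ(2v\Lambda+B_v)\big].
\end{equation}
Our main unknown is $Y=\ell g/N$. In terms of it,
\[
\Lambda=\ell-NY,\qquad J=N(1-Y),\qquad\Theta:=\frac gJ=\frac Y{\ell(1-Y)},
\]
and \eqref{planar} gives
\begin{equation}\label{Yeq}
NB\,Y_v=f(v,Y):=\Lambda\Big[\frac2v(v^2\Lambda+B)\Theta-2v\Lambda-B_v\Big]-\frac{\kappa BY}{v^2}.
\end{equation}
The coefficient $NB$ depends only on $v$, and its zeros are $v_2,v_3,v_5$. The function $(1-Y)f$ is a polynomial in $Y$.

Let $1<r\le r_c$. At $v=v_2$ we have $N\ge0$, and $\Lambda\ge\kappa/v_2-d>0$ for $Y\le1$. Also
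\[
\ell(1-Y)f(v_2,Y)/\Lambda=2v_2\Lambda\big((\ell+1)Y-\ell\big)-\ell B_v(v_2)(1-Y).
\]
The right side is concave in $Y$, negative for $Y<\ell/(\ell+1)$, and positive at $Y=1$. Thus $f(v_2,\cdot)$ has exactly one zero $Y_2$ in $(-\infty,1)$. At this zero $f_Y>0$ and $\Theta\ge1$, with $\Theta>1$ if $r<r_c$. For $r<r_c$ we set
\begin{equation}\label{R}
R(r)=1+\frac{f_Y}{NB_v}\Big|_{(v_2,Y_2)}.
\end{equation}
Near $v_2$, two solutions of \eqref{Yeq} tending to $Y_2$ differ by an amount $\asymp|v-v_2|^{R-1}$, and the corresponding values of $\sigma$ by $\asymp|v-v_2|^R$. So $R$ is the ratio of eigenvalues used in \cite{MRRS1,BCLGS,SWWZ}.

\subsection{The interior solution curve}

\begin{lemma}\label{Lem.int}
Let $\kappa>0$. Up to scaling, the profile equations have exactly one smooth radial solution near $z=0$ with $S_E(0)>0$, and it is real analytic. If $r\le r_c$, then along this solution $v$ decreases from $v_6$ to $v_2$, with $\Lambda,J,g>0$. The resulting solution $Y_F(v;r)$ of \eqref{Yeq} is analytic in $(v,r)$ for $v_2<v<v_6$, and $Y_F\to Y_2$ as $v\downarrow v_2$.
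\end{lemma}
\begin{proof}
For a smooth solution, $\Lambda\to0$, $v'\to0$ and $\sigma\to\infty$ as $x\to-\infty$. Hence $v\to v_6$, and $\Lambda>0$ because $B(v_6)>0$. The point $(v_6,0)$ is a saddle of \eqref{planar} with eigenvalues $-d$ and $2$. So the solution is the branch $\Lambda>0$ of its unstable manifold, which depends analytically on $r$. Conversely, on this branch $v$ and $\Lambda$ are convergent power series in $Z^2$, with $\Lambda\asymp Z^2$. Then $Z^2\sigma^2=Z^2(v^2+B/\Lambda)$ is positive and analytic in $Z^2$. Near the saddle $J\sim2\Lambda/(d+2)>0$ and $g>0$.

The line $\Lambda=0$ is invariant. By \eqref{planar}, where $B>0$ and $\Lambda>0$,
\begin{equation}\label{trap}
J=0<g\ \Longrightarrow\ J'=\Lambda'>0,\qquad g=0<J,\ \ 2\ell v+B_v>0\ \Longrightarrow\ g'>0.
\end{equation}
The point $J=g=0$ is an equilibrium. Thus $\Lambda,J,g$ stay positive as long as $v>v_2$. If $r\le r_c$, there is no equilibrium with $v_2<v<v_6$ and $0\le\Lambda\le\ell$, so $v$ decreases to $v_2$. We have $0<Y_F<1$. For $v$ near $v_2$ and $Y\in(0,1)$ outside a given neighborhood of $Y_2$, the function $f$ is bounded away from zero and has the sign of $Y-Y_2$. Since $NB>0$ and $\int dv/(NB)$ diverges at $v_2$, it follows that $Y_F\to Y_2$.
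\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(i)]
Consider a profile with $r\ge r_c$. The first equation in \eqref{ODE} reads $(Z^dS_E^\ell v)'=\kappa Z^dS_E^\ell$, so $v$ has the sign of $\kappa$. As $v\to1$, we get $\kappa>0$ and $v>0$. We show that $\sigma\ge v$ everywhere, which contradicts $(v,\sigma)\to(1,0)$.

If $r>r_+$, then $B>0$ while $v\le1$, so that $\sigma>v$ and $\Lambda>0$. At $v=1$ we would have $v'=\kappa-d-\Lambda<0$. Thus $v<1$ and $\sigma>v$ for all $x$.

If $\ell\le d$ and $r\le r_+$, then $v_2\le v_5$. The region $\{\Lambda,J,g>0\}$ lies in $v>v_5$, and $v_5$ is not reached at finite $x$ because $J<N$. By \eqref{trap} the solution stays in this region, where $\sigma^2-v^2=B/\Lambda>0$.

If $\ell>d$ and $r=r_+$, Lemma \ref{Lem.int} shows that the solution crosses the double root $v_2>v_5$ of $B$ with $\Lambda,J,g>0$. Here $r<2$, so $2\ell v+B_v=2(\ell+k)v-\kappa+2-r>0$ for $v\ge v_5$. Again \eqref{trap} applies, and $\sigma\ge v$.
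\end{proof}

\subsection{Sketch of the proof}
The difficulty is to find speeds at which $Y_F$ is smooth at $v_2$ and continues to $(v,\sigma)=(1,0)$. The papers \cite{MRRS1,BCLGS,SWWZ} do so by estimating about $R$ Taylor coefficients at the sonic point. We argue differently.

\textbf{Step 1.} $Y_F$ is smooth at $v_2$ exactly when its continuation through the upper half-plane is real to the left of $v_2$. This condition is analytic in $r$, even across integer values of $R$, and it fails for $r$ near $1$. So it holds on a discrete set (Section \ref{Sec.local}).

\textbf{Step 2.} For $r$ near $r_c$ there is a saddle just to the left of $v_2$. The difference between $Y_F$ and its separatrix, at a point between the two, has the form $A\exp\big(-\pi(1-i)R+o(R)\big)$. The amplitude $A$ is holomorphic in a sector of opening $4\pi/3$ in the variable $1/R$, and $A\not\equiv0$ by Step 1. In so wide a sector, $A$ cannot vanish to infinite order. Whatever its order of vanishing, the difference therefore turns once around the origin each time $R$ increases by about $2$ (Section \ref{Sec.sonic}).

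\textbf{Step 3.} When the difference is positive, the solution is global. When it is negative, it is not (Section \ref{Sec.global}).

Repulsivity is proved in Section \ref{Sec.rep}, and Theorem \ref{Stab} in Section \ref{Sec.stab}.

\section{Local solutions around the sonic point}\label{Sec.local}

Let $\cS$ be the set of $r\in(1,r_c)$ for which $Y_F(\cdot\,;r)$ extends holomorphically to $v_2$.

\subsection{A criterion for smoothness}

\begin{lemma}\label{Lem.node}
Let $F(\omega,Y,\alpha)$ be real analytic near the origin, with $F(0,0,0)=0$ and $F_Y(0,0,0)>0$. Let $Y(\omega;\alpha)$ be a family of real solutions of $\omega Y_\omega=F$, analytic near $(\omega,0)$ for each small $\omega>0$, with $Y(\omega;0)\to0$ as $\omega\downarrow0$. There is $\omega_1>0$ such that, for small real $\alpha$, $Y(\cdot\,;\alpha)$ extends to a bounded holomorphic function on $\{0<|\omega|\le\omega_1,\ 0\le\arg\omega\le\pi\}$. The function $I(\alpha)=\im Y(-\omega_1;\alpha)$ is real analytic, and the following are equivalent:
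\begin{enumerate}[(i)]
\item $I(\alpha)=0$;
\item $Y(\cdot\,;\alpha)$ extends holomorphically to $0$;
\item $Y(\cdot\,;\alpha)\in C^\infty([0,\omega_1])$.
\end{enumerate}
In this case the holomorphic extension is the only $C^\infty$ continuation to $\omega<0$.
\end{lemma}
\begin{proof}
Take $\delta$ small, and then $\omega_1$ and $\alpha$ small. Then $|Y(\omega_1;\alpha)|<\delta$, and $[-\delta,\delta]$ is invariant as $\omega$ decreases to $0$. On an arc $\omega=\varrho e^{i\vartheta}$ the equation is $\pa_\vartheta Y=iF$. By Gr\"onwall's inequality the solution exists for $0\le\vartheta\le\pi$, with $|Y|\le C\delta$. This gives the extension and the analyticity of $I$.

If (i) holds, $Y$ is real on both sides of $0$. Reflection gives a bounded holomorphic function on a punctured disc, whence (ii). Clearly (ii) implies (iii). Assume (iii), and let $T_n$ be the Taylor polynomial of degree $n$. It solves the equation up to $O(|\omega|^{n+1})$, so Gr\"onwall's inequality on arcs gives $Y-T_n=O(|\omega|^{n+1})$ in the half-disc. On the negative axis, $\im Y$ therefore vanishes to infinite order at $0$. It also satisfies $|\omega\pa_\omega\im Y|\le C|\im Y|$ there, so it is zero. The same argument, applied to the difference of two solutions, proves the last assertion.
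\end{proof}

\subsection{Speeds close to one}

\begin{lemma}\label{Lem.one}
If $r>1$ is close to $1$, then $r\notin\cS$.
\end{lemma}
\begin{proof}
Put $\beta=v_3/v_2$ and $\mu=\kappa/v_2-d$. Both are analytic near $r=1$, vanish there, and are positive for $r>1$. Introduce
\[
\theta=\frac{1-v_2/v}\mu,\qquad\varphi=\frac{\sigma^2}{v^2}-1=\frac{\mu\theta b}\Lambda,\qquad b=k(1-\beta+\beta\mu\theta).
\]
The interior curve corresponds to $0<\theta<1/(d+\mu)$. From $\mu\theta'=-(1-\mu\theta)J$ and $\varphi'=-2(1+\varphi)(g-J)$ we obtain
\begin{multline}\label{M}
\cM[\varphi]:=(1-\mu\theta)\big[\theta b-(1-(d+\mu)\theta)\varphi\big]\varphi_\theta\\
-2(1+\varphi)\big[(1+\mu-(d+\mu)\mu\theta)\varphi-(1+\tfrac1\ell)\mu\theta b\big]=0.
\end{multline}
The first bracket equals $\varphi J/\mu$, so it is positive on the interior curve. If $r\in\cS$, then $\varphi$ is holomorphic at $\theta=0$, with $\varphi(0)=0<\varphi_\theta(0)$.

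In the variable $u=1/(1+\varphi)$, equation \eqref{M} is
\begin{equation}\label{thetau}
2u\theta_u=(1-\mu\theta)\frac{(1-(d+\mu)\theta)(1-u)-u\theta b}{(1+\mu-(d+\mu)\mu\theta)(1-u)-(1+\frac1\ell)\mu u\theta b}.
\end{equation}
As $u\asymp Z^2$ near the origin, the interior curve begins as the Briot--Bouquet solution at $(u,\theta)=(0,1/(d+\mu))$, where the exponent is $-d/2$. This solution is analytic in $r$ near $r=1$, on each interval $[0,u_0]$ with $u_0<1$. At $r=1$ it solves the linear equation
\begin{equation}\label{lin}
2u(1-u)\theta^0_u=1-u-(d-u)\theta^0,
\end{equation}
and it is positive on $[0,1)$. Its Taylor coefficients at $0$ satisfy $\theta_1=-k/(d(d+2))$ and $(2n+d)\theta_n=(2n-1)\theta_{n-1}$ for $n\ge2$. The radius of convergence is thus $1$. The only singular point of \eqref{lin} on the unit circle is $u=1$, so $\theta^0$ is not holomorphic there.

\emph{Case $k\ge3$.} Write $\omega=1-u$ and $\theta=\omega\eta$. Then \eqref{thetau} has the form $\omega\eta_\omega=F(\omega,\eta,r)$, where $F$ is analytic near $(0,1/(k-2),1)$ and $F(0,\eta,1)=(k/2-1)\eta-1/2$. At $r=1$ this equation is linear with a positive exponent, so $\eta\to1/(k-2)$ as $\omega\downarrow0$. Lemma \ref{Lem.node} applies with $\alpha=r-1$, and $I(0)\neq0$. Hence, for $r$ near $1$, $\theta$ is not holomorphic at $u=1$, and $r\notin\cS$.

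\emph{Case $k\in\{1,2\}$.} Suppose that $r\downarrow1$ along a sequence in $\cS$, and write $\varphi=\sum_{j\ge1}\varphi_j\theta^j$. With $b_0=k(1-\beta)$, the first three orders of \eqref{M} give
\begin{align*}
\varphi_1^2+(2+2\mu-b_0)\varphi_1&=2(1+\tfrac1\ell)\mu b_0,\\
(2b_0-3\varphi_1-2-2\mu)\varphi_2&=O(\mu^2+\varphi_1^2),\\
(3b_0-4\varphi_1-2-2\mu)\varphi_3&=O(\mu+\varphi_1+|\varphi_2|+\varphi_2^2).
\end{align*}
Since $\varphi_1>0$ and $b_0<2$, we have $\varphi_1\to0$. If $k=2$, the coefficient of $\varphi_2$ tends to $2$. If $k=1$, then $\varphi_1=O(\mu)$ and that coefficient is at most $-2\mu$. In both cases $\varphi_2\to0$, and then $\varphi_3\to0$.

Let $\bar\varphi=\varphi_1\theta+\varphi_2\theta^2+\theta^3$. Then $\theta^{-3}\cM[\bar\varphi]$ is a polynomial that converges to $3k-2-3\theta^2+(3d-2)\theta^3$. So $\cM[\bar\varphi]>0$ on $(0,1/2]$ for $r$ near $1$. The exponent of \eqref{lin} at $u=1$ is $k/2\ge1/2$, so $\theta^0=O((1-u)^{2/5})$. Fix $u_0<1$ with $\theta^0(u_0)^3<(1-u_0)/u_0$. For $r$ near $1$ we then have $\varphi>\bar\varphi$ at $\theta(u_0)$. At a largest $\theta<\theta(u_0)$ with $\varphi=\bar\varphi$ we would have $\bar\varphi_\theta\le\varphi_\theta$, and hence $\cM[\bar\varphi]\le\cM[\varphi]=0$. Therefore $\varphi>\bar\varphi$ on $(0,\theta(u_0)]$. This forces $\varphi_3\ge1$, a contradiction.
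\end{proof}

\begin{corollary}\label{Cor.discrete}
The set $\cS$ is discrete in $(1,r_c)$.
\end{corollary}
\begin{proof}
By Lemmas \ref{Lem.int} and \ref{Lem.node}, $\cS$ is locally the zero set of a real analytic function of $r$. Such a subset of an interval is either discrete or the whole interval. Lemma \ref{Lem.one} excludes the second possibility.
\end{proof}

\section{Solution curve passing through the sonic point}\label{Sec.sonic}

\subsection{Complex time}
Let $v_s=v_5$ if $\ell\le d$ and $v_s=v_3$ if $\ell>d$, and put $\eps=v_2-v_s$. Let $p=2$ if $\ell=d$ and $p=1$ otherwise. By Lemma \ref{Lem.pos}, the quantities $r,v_2,v_3,v_5$ are holomorphic functions of $\eps$ near $0$, and $\eps\downarrow0$ corresponds to $r\uparrow r_c$. Denote by $(v_*,Y_*)$ the value of $(v_2,Y_2)$ at $r_c$. For a constant $\lambda>0$, set
\[
X=(v-v_s)^p/\lambda,\qquad a=\eps^p/\lambda.
\]
Then $NB\,\pa_v=\lambda c(v,\eps)X(X-a)\pa_X$, where $c$ is holomorphic and $c(v_*,0)>0$. For $\ell=d$ this uses Lemma \ref{Lem.pos}(c). We choose $\lambda$ so that \eqref{Yeq} becomes
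\begin{equation}\label{normal}
X(X-a)Y_X=F(v,Y,\eps),\qquad F(v_*,Y_*,0)=0,\quad F_Y(v_*,Y_*,0)=1,
\end{equation}
with $F=f/(\lambda c)$. In particular,
\begin{equation}\label{Ra}
R=1+F_Y(v_2,Y_2,\eps)/a.
\end{equation}
Define a complex time $\tau$ by
\[
X=\frac a{1-e^{-a\tau}}\qquad(X=1/\tau\text{ if }a=0).
\]
Then $dX/d\tau=-X(X-a)$ and $dY/d\tau=-F$. The poles of $X$ form the set $\mathcal P=(2\pi i/a)\Z$, with $\mathcal P=\{0\}$ if $a=0$, and
\[
|X|\lesssim|a|+\dist(\tau,\mathcal P)^{-1}.
\]
The function $X$ has no zeros. We define $v=v_s+(\lambda X)^{1/p}$ along each path by continuation from a point $\tau_0>0$, to be fixed now, at which we take the principal branch.

Choose $\delta_0>0$ such that $|F_Y-1|\le1/4$ when $|v-v_*|,|Y-Y_*|,|\eps|\le\delta_0$, and let $\DD=\{|Y-Y_*|\le\delta_0\}$. Consider a path whose tangent has argument in $[-\pi/3,\pi/3]$, with arc length $\varsigma$. As long as $|v-v_*|\le\delta_0$, solutions $Y,\widetilde Y$ with values in $\DD$ satisfy
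\begin{equation}\label{contract}
\frac{d|Y-Y_*|}{d\varsigma}\le-\frac14|Y-Y_*|+C\big(|X|^{1/p}+|\eps|\big),\qquad\frac{d|Y-\widetilde Y|}{d\varsigma}\le-\frac14|Y-\widetilde Y|.
\end{equation}
Call such a path \emph{admissible} if it stays at distance at least $\tau_0/2$ from $\mathcal P$. We fix $\tau_0$ large, and then $\eps_0$ small, so that the following hold for $|\eps|<\eps_0$.
\begin{itemize}
\item A solution that starts in $\DD$ continues along any admissible path and stays in $\DD$. This follows from \eqref{contract}.
\item The value $Y_F(\tau_0)$ of the interior solution at $\tau=\tau_0$ is holomorphic in $\eps$ and lies in $\DD$. This follows from Lemma \ref{Lem.int} at $r=r_c$.
\end{itemize}
We decrease $\eps_0$ below without further comment.

\subsection{The mismatch with the separatrix}
Let
\[
\Sigma=\{\eps:\ 0<|\eps|<\eps_0,\ |\arg\eps|<2\pi/(3p)\},
\]
so that $|\arg a|<2\pi/3$ on $\Sigma$. Near $v_s$, equation \eqref{normal} reads $(v-v_s)Y_v=pF/(X-a)$. Its exponent $-pF_Y/a$ is not a positive real number, because $|\arg F_Y|<\pi/3$. So there is a unique holomorphic solution $Y_S$ at $v_s$ with $Y_S(v_s)=Y_*+O(\eps)$, and it is holomorphic in $\eps\in\Sigma$. For $\eps>0$ it is the separatrix of the saddle.

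We continue $Y_S$ along the following three pieces:
\begin{enumerate}[(1)]
\item the ray from infinity with direction $e^{-i(\arg a)/2}$ that ends at $-i\tau_0-1/|a|$;
\item the horizontal segment from this point to $-i\tau_0$;
\item the segment from $-i\tau_0$ to $\tau_0$.
\end{enumerate}
At the far end of the ray $\re(a\tau)\to-\infty$, so $v\to v_s$. The path is admissible. Indeed, the ray lies in $\re\tau\le-1/|a|$, and the nonzero poles are at distance at least $\pi/|a|$ from the parallel line through $0$. The two segments lie in $\tau_0/\sqrt2\le|\tau|\le\tau_0+1/|a|$. Since the path varies continuously with $\eps$, the function
\[
A(\eps)=Y_F(\tau_0)-Y_S(\tau_0)
\]
is holomorphic on $\Sigma$, and $|A|\le2\delta_0$.

For $|\arg a|<\pi/24$, the segment from $\tau_0$ to $\tau_-=\pi(1-i)/a$ is admissible. Continue both solutions along it and set
\[
D(\eps)=Y_F(\tau_-)-Y_S(\tau_-).
\]
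On this segment $|X|+|a|\lesssim1/|\tau|$. By \eqref{contract} both solutions are $Y_*+O(|\tau|^{-1/p})$. Their difference thus solves a linear equation with coefficient $-1+O(|\tau|^{-1/p})$, and
\begin{equation}\label{DA}
D=A\exp\Big(-\frac{\pi(1-i)}a+o\Big(\frac1{|a|}\Big)\Big)\qquad(\eps\to0),
\end{equation}
where the exponent is holomorphic in $\eps$.

\begin{lemma}\label{Lem.real}
Let $0<\eps<\eps_0$. Then $r\in\cS$ if and only if $D(\eps)$ is real. In that case $D(\eps)$ is the difference of the real solutions $Y_F$ and $Y_S$ at a point of $(v_s,v_2)$.
\end{lemma}
\begin{proof}
The strip $-\pi/a<\im\tau<0$ is mapped by $X$ onto the upper half-plane. Its lower boundary corresponds to $v\in(v_s,v_2)$, and $\re\tau\to+\infty$ corresponds to $v\to v_2$. Along admissible rays, $Y_F$ extends to the wedge $|\arg(\tau-\tau_0)|\le\pi/3$. Hence $Y_F(\tau_-)$ is a value of the continuation of $Y_F$ around $v_2$ through the upper half-plane. By Lemma \ref{Lem.node}, it is real exactly when $r\in\cS$.

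The solution $Y_S$ extends along horizontal lines to the strip $-\pi/a\le\im\tau\le-\tau_0$. It extends along rays from $-i\tau_0$ to the triangle with vertices $-i\tau_0,\tau_0,\tau_-$. So $Y_S(\tau_-)$ is the value obtained along the line $\im\tau=-\pi/a$, where $Y_S$ is the real separatrix.
\end{proof}

\begin{lemma}\label{Lem.order}
There are an integer $j\ge0$ and a complex number $\alpha\ne0$ such that $A(\eps)=\alpha\eps^j(1+o(1))$ as $\eps\to0$ in $\Sigma$.
\end{lemma}
\begin{proof}
If $A\equiv0$, then $D\equiv0$ by \eqref{DA}, and $\cS$ contains an interval by Lemma \ref{Lem.real}. This contradicts Corollary \ref{Cor.discrete}. So $A\not\equiv0$.

For a large integer $n$ put $\varrho_n=(\lambda/n)^{1/p}$, so that $|\eps|\le\varrho_n$ means $|a|\le1/n$. Define $A_n$ like $A$, but replace $Y_S$ by the solution equal to $Y_*$ at $-i\tau_0-n$, continued horizontally to $-i\tau_0$ and then to $\tau_0$. This path is admissible for every value of $\arg a$. Hence $A_n$ is holomorphic, and bounded by $2\delta_0$, on the \emph{full} disc $|\eps|\le\varrho_n$. By \eqref{contract},
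\[
|A_{n+1}-A_n|\le2\delta_0e^{-n/4}\ \text{ for }|\eps|\le\varrho_{n+1},\qquad|A-A_n|\le2\delta_0e^{-n/4}\ \text{ for }\eps\in\Sigma,\ |\eps|\le\varrho_n.
\]
By Cauchy's estimates, the $j$-th Taylor coefficient $\alpha_{n,j}$ of $A_n$ has a limit $\alpha_j$, and for $j\le n/8$,
\[
|\alpha_{n,j}-\alpha_j|\le2\delta_0\sum_{i\ge n}e^{-i/4}\varrho_{i+1}^{-j}\le Ce^{-n/4}\varrho_n^{-j}.
\]
Here we used $(\varrho_n/\varrho_{i+1})^j\le e^{(i+1-n)/8}$. Consequently, for $M\le n/8$ and $\eps\in\Sigma$ with $|\eps|\le\varrho_n/2$,
\begin{equation}\label{Gevrey}
\Big|A(\eps)-\sum_{j\le M}\alpha_j\eps^j\Big|\le Ce^{-n/4}+C(|\eps|/\varrho_n)^{M+1},
\end{equation}
with $C$ independent of $n$ and $M$.

Suppose that all $\alpha_j$ vanish. Taking $n=\lfloor(2^p|a|)^{-1}\rfloor$ and $M=\lfloor n/8\rfloor$ gives $|A|\le Ce^{-c/|a|}$ on $\Sigma$. In the variable $1/a$, the set $\Sigma$ contains a closed right half-plane. A bounded holomorphic function on a half-plane that decays exponentially along the boundary is zero, since its logarithmic Poisson integral is $-\infty$. This is a contradiction. Now let $M$ be the first index with $\alpha_M\neq0$, and take $n=\lfloor\ln^2|\eps|\rfloor$ in \eqref{Gevrey}. The right side is then $o(|\eps|^M)$.
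\end{proof}

\begin{proposition}\label{Prop.seq}
Near $r_c$, the set $\cS$ is an infinite increasing sequence tending to $r_c$, along which $D$ is nonzero and alternates in sign. The terms $r_n$ with $D>0$ satisfy $R(r_{n+1})-R(r_n)\to2$.
\end{proposition}
\begin{proof}
Let $\zeta=1/a$. By \eqref{DA} and Lemma \ref{Lem.order}, for large $|\zeta|$ with $|\arg\zeta|<\pi/24$ the function $D$ has no zeros, and $\log D=-\pi(1-i)\zeta+o(|\zeta|)$. Cauchy's estimate gives $\frac d{d\zeta}\arg D\to\pi$ as $\zeta\to+\infty$ on the real axis. By \eqref{Ra}, $dR/d\zeta\to1$. The claims follow from Lemma \ref{Lem.real}.
\end{proof}

\section{Global extension of the solution curve}\label{Sec.global}

Let $r<r_c$ be close to $r_c$. By Lemma \ref{Lem.int}, any profile starts along $Y_F$. It reaches $v_2$ at a finite $x$, because $J\to N(1-Y_2)>0$ there. By Lemma \ref{Lem.node} it follows that $r\in\cS$ and that the profile continues along the holomorphic extension of $Y_F$. Conversely, for $r\in\cS$ this extension defines a real analytic solution of \eqref{ODE} across the sonic point, which we place at $x=0$. Theorem \ref{Main}(ii), \eqref{decay} and \eqref{outgoing} thus follow from Proposition \ref{Prop.seq} and the next result.

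\begin{proposition}\label{Prop.global}
Let $r\in\cS$ be close to $r_c$. If $D>0$, the solution extends to a real analytic profile satisfying \eqref{decay} and \eqref{outgoing}. If $D<0$, it does not extend to a profile.
\end{proposition}
\begin{proof}
On $(v_s,v_2)$ we have $NB<0$, and $Y_F-Y_S$ has the sign of $D$. By \eqref{contract} on the line $\im\tau=-\pi/a$, we have $Y_S\to Y_*$ uniformly on this interval as $\eps\to0$. It follows that, for small $\eps$,
\begin{equation}\label{sep}
\operatorname{sgn}(Y-Y_S)\big(f(v,Y)-f(v,Y_S)\big)\ge c\min\{|Y-Y_S|,1\}
\end{equation}
for $Y_S<Y<1$, and also for $Y<Y_S$ if $\ell>d$. Indeed, for $Y\in\DD$ this comes from $f_Y>0$. For $Y_*+\delta_0\le Y\le1$, the continuous function $(1-Y)f$ is positive at $\eps=0$, $v=v_*$. If $\ell>d$ and $Y\le Y_*-\delta_0$, then $\Lambda\gtrsim1+|Y|$, $-1/\ell<\Theta\le1-c$, and $f=2v\Lambda^2(\Theta-1)+O(\eps\Lambda)$. Since $\int dv/|NB|$ diverges at $v_s$, \eqref{sep} shows in these cases that $|Y_F-Y_S|$ increases as $v$ decreases, and cannot stay bounded down to $v_s$.

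\emph{The case $D>0$.} Here $Y_F\to1$ at some $v_A\in(v_s,v_2)$. Up to that point $\Lambda\ge\ell-N>0$ and $0<\sigma<v$. At a point with $J=0$ and $v_s<v<v_2$ we have $0<\Lambda<\ell$, so \eqref{planar} gives
\[
J'=\Lambda'=2\Lambda^2\sigma^2g/B<0.
\]
Thus $v_A$ is reached at a finite $x_A$, and afterwards $J<0$ as long as $v<v_2$. On this arc $v$ increases, and $\sigma$ decays exponentially because $\ell g=N-J>N(v_A)>0$. In the region $0<\sigma<v$ the system \eqref{ODE} is regular, and
\begin{equation}\label{veq}
(v^2-\sigma^2)v'=v(1-v)(r-1+v)+\sigma^2(dv-\kappa).
\end{equation}
Hence $v$ crosses $v_2$. It cannot return, since $v'=\kappa-dv_2>0$ at $v=v_2$. From then on $\Lambda<0$, $\sigma'<-\sigma$ and $\sigma<v_2<v$. By \eqref{veq}, $v$ is bounded and tends to $1$. So the solution is global, and $\sigma<v$ for $x>0$, which is \eqref{outgoing}.

The linearization at $(v,\sigma)=(1,0)$ is $-r\,\mathrm{Id}$. By Poincar\'e's linearization theorem, $1-v$ and $\sigma$ are convergent power series in $e^{-rx}$ without constant term. Since $\sigma'/\sigma=-r+O(e^{-rx})$, we have $\sigma\asymp e^{-rx}$ for large $x$. This proves \eqref{decay}.

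\emph{The case $D<0$.} Suppose that the solution is a profile. While $v>v_s$ we have $Y_F<Y_S<1$, so $J>0$. If $\ell>d$, then $J\ge c>0$ and $Y_F\to-\infty$. Thus $\Lambda\to+\infty$ at a finite $x$, which is impossible.

Let $\ell\le d$. As $v\to1$ at infinity, the solution reaches $v_s=v_5$ at a finite $x$. There $J>0$, because $J=0$ would be the equilibrium $(v_5,\ell)$ of \eqref{planar}. For $v_3<v<v_5$, the equality $J=0$ would imply $g<0$ and $J'>0$. So $J$ stays positive, and $v$ passes through this whole interval with $\Lambda>\ell$ and $\Theta<0$. Let $I=(v_5-\sqrt\eps,v_5)$ if $\ell<d$, and $I=(v_5-\eps/2,v_5)$ if $\ell=d$. On $I$ we have $B_v\ge-C\eps$, and \eqref{planar} gives
\[
B\Lambda_v=\Lambda\big[B_v+2v\Lambda-2\sigma^2\Lambda\Theta/v\big]\ge v\Lambda^2.
\]
Hence $(1/\Lambda)_v\ge v/|B|$, and so $\int_Iv\,dv/|B|\le1/\ell$. But this integral tends to infinity as $\eps\to0$.
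\end{proof}

\section{Proof of repulsivity}\label{Sec.rep}

We now prove \eqref{repuls} and Theorem \ref{Main}(iv). Interior repulsivity was obtained in \cite{MRRS1,BCLGS,CLGSSS,SWWZ} in various ranges of the parameters. Here one barrier covers all $d$ and $\ell$. Put
\[
q=\frac{\sigma^2}{v^2},\qquad L=\frac\Lambda\ell,\qquad P=\frac B{v^2}=(q-1)\Lambda,\qquad H=g-J=\frac\kappa v-k-(\ell+1)L.
\]
After division by $v$, the inequality in \eqref{repuls} is
\begin{equation}\label{rep2}
\min\{1-J,1\}>\sqrt q\,|L|.
\end{equation}
Where $\Lambda>0$, the numbers $P$ and $q-1$ have the same sign, so
\begin{equation}\label{G}
1-J-\sqrt q\,L=H-\frac P{\ell(1+\sqrt q)}\ge G:=H-\frac P{2\ell}.
\end{equation}
Let $\Pi=vP_v/P=\frac{v_2}{v-v_2}+\frac{v_3}{v-v_3}$. Then $P'=-J\Pi P$, and \eqref{planar} gives $\Lambda'/\Lambda=-J\Pi+2(\Lambda+P)H/P$. Therefore, at a zero of $G$,
\begin{equation}\label{Gprime}
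G'=J\big(k+\chi(1+\Pi)\big)-(\ell+1)L\Big(L+\frac P\ell\Big),\qquad\chi:=\frac\kappa v-k=(\ell+1)L+\frac P{2\ell}.
\end{equation}

\begin{proof}[Proof of \eqref{repuls}]
For $x<0$ we have $J,L,P>0$, so it suffices to show that $G>0$. Let $\xi=1-v_2/v$. Since $v_5<v_2<v<v_6$,
\[
\xi\le\frac\ell{\ell+d},\qquad P\le k\xi,\qquad N\ge(\ell+d)\xi,\qquad1+\Pi\ge\frac1\xi.
\]
In particular $P/(2\ell)\le k/(2(\ell+d))<1$. As $H\to1$ when $x\to-\infty$, the function $G$ is initially positive. At a zero of $G$ we have $(\ell+1)J=N-P/2$, and hence
\[
J(1+\Pi)\ge1+\frac k{2(\ell+1)}>1+\frac P{2\ell}>1-J+\frac P{2\ell}=L+\frac P\ell.
\]
Since $\chi>(\ell+1)L$, \eqref{Gprime} gives $G'>0$. So $G$ has no zero for $x<0$. At $Z=1$ we have $G=J(\Theta-1)>0$, and at $Z=0$ the left side of \eqref{repuls} equals $v_6>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(iv)]
Let $d=3$ and $1\le\ell\le3$. The left side of \eqref{repuls} tends to $1$ as $Z\to\infty$, so we need only prove \eqref{rep2} for $x>0$. We follow the arcs found in Proposition \ref{Prop.global}.

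For $0<x\le x_A$, the quantities $J\ge0$, $g$ and $P$ are $O(\eps)$. Also $(v_2+v_3)/2\le v_5<v<v_2$, so
\[
1+\Pi=\frac{v^2-v_2v_3}{(v-v_2)(v-v_3)}<0.
\]
By \eqref{Gprime}, $G'<0$ at any zero of $G$. Since $G(x_A)=g-P/(2\ell)>0$, we get $G>0$ on this arc, and \eqref{rep2} follows from \eqref{G}. For $x>x_A$ and $v\le v_2$ we have $J<0$, $0\le L<1$ and $q<1$, so \eqref{rep2} is clear.

On the last arc, $\sigma<v_2<v$. We claim that $1-v>c\sigma^2$, where $c=(1-v_2)/v_2^2$; this barrier is taken from \cite{SWWZ}. The claim holds at the start of the arc. At a point of equality, \eqref{veq} gives
\[
(v^2-\sigma^2)\Big(\ln\frac{1-v}{\sigma^2}\Big)'=Q(v):=v^2-(r-1)v+\frac{\kappa-2-v}c+\frac{2B}\ell.
\]
The quadratic $Q$ is convex and vanishes at $v_2$. At $r=r^*$ one computes
\[
(\ell+\sqrt3)Q_v(v_2)=\sqrt3-1+(6\sqrt3-9)/\ell>0.
\]
So $Q>0$ for $v>v_2$ when $r$ is near $r^*$, and the claim follows. In particular $v<1$. Then $J<0$: for $v<v_6$ because $\Lambda<0$, and for $v\ge v_6$ by \eqref{veq}. Finally,
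\[
\sqrt q\,|\Lambda|=\frac{\sigma B}{v(v^2-\sigma^2)}<\frac{2v_2(v-v_3)}{v(v+v_2)}<1\le\ell.\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{Main}.

\section{Proof of Theorem \ref{Stab}}\label{Sec.stab}

The notation of this section is independent of that of Sections \ref{Sec.ODE}--\ref{Sec.rep}. We use the classical local theory \cite{Kato,Majda,MN}. If $(\mathbf u_0,\rho_0-1)\in H^\infty$ and $\inf\rho_0>0$, there is a unique smooth solution, which depends continuously on the data. It continues as long as $\rho$ is bounded below and a fixed high Sobolev norm is bounded.

\subsection{The perturbation and its energy}
Write $\Phi=(\mathbf U,S)$ and $\cD=\pa_s+z\cdot\nabla+r-1$. Let $e_0$ be the basis vector of the $S$ component, and define the symmetric matrices
\[
Q_i(\Phi)=\mathbf U_i\,\mathrm{Id}+\frac S\ell(e_i\otimes e_0+e_0\otimes e_i),\qquad Q(\Phi)=\sum_{i=1}^dQ_i(\Phi)\pa_i.
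\]
Then \eqref{SS} is $\cD\Phi+Q(\Phi)\Phi=\cV$, where $\cV=(\fa\cA\mathbf U,0)$ and $\fa=C_\dis e^{-\delta_\dis s}S^{-\ell}$. Put $\delta=\min\{\delta_\dis,r\}$ for Navier-Stokes and $\delta=r$ for Euler. The initial time $s_0=-\frac1r\ln T$ will be large.

Let $\chi=\chi_0(e^{-s}z)$, where $0\le\chi_0\le1$ is smooth, equals $1$ for $|y|\le1/8$, and vanishes for $|y|\ge1/4$. With $\Phi_E=(\mathbf U_E,S_E)$, set
\[
\Phi_b=(\mathbf U_b,S_b)=\chi\Phi_E+(1-\chi)e^{-(r-1)s}(0,\ell r),\qquad\Psi=\Phi-\Phi_b.
\]
Outside the support of $\chi$, $\Phi_b$ is the state $\mathbf u=0$, $\rho=1$. Since $(\pa_s+z\cdot\nabla)\chi=0$,
\begin{equation}\label{pert}
\cD\Psi+Q(\Phi)\Psi+Q(\Psi)\Phi_b=\cV-\cE,\qquad\cE=Q(\Phi_b)\Phi_b-\chi Q(\Phi_E)\Phi_E,
\end{equation}
and $\cE$ is supported in $e^s/8\le Z\le e^s/4$.

Fix $1<Z_1<Z_2<Z_3<Z_4$ such that \eqref{repuls} holds for $Z\le Z_4$, and let $\BB=\{Z<Z_3\}$. Choose smooth positive radial functions $\varrho$ and $\psi$ as follows. We take $\varrho=1$ on $\BB$ and $\varrho=Z$ for large $Z$. We take $\psi$ nonincreasing, constant for $Z\le Z_1$, with $\pa_Z\psi<0$ for $Z\ge Z_2$ and $\psi=Z^{-r}$ for large $Z$. The local length scale is
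\[
h=\chi\varrho+(1-\chi)e^s\asymp\min\{\langle z\rangle,e^s\}.
\]
It satisfies $(\pa_s+z\cdot\nabla)h=h$ outside a fixed ball. By \eqref{decay},
\begin{equation}\label{symbol}
|\nabla^jh|\lesssim h^{1-j},\qquad S_b\asymp h^{1-r},\qquad|\nabla^j\Phi_b|\lesssim h^{1-r-j}.
\end{equation}
For $m\ge2d+6$, $K\ge1$ and $0<\eta<1$, define
\[
W_j=e^{2\eta s+K\chi\psi}h^{2(r-1+j-\eta)-d},\qquad\fe=\sum_{j=0}^mW_j|\nabla^j\Psi|^2,\qquad E=\int\fe\,dz.
\]
The background and the weights do not depend on $z$ for $Z\ge e^s/4$. So what follows applies to both $\R^d$ and $\T^d$, and for bounded $s$ the norm $\sqrt E$ is equivalent to that of $H^m$. The operator $\pa_s+z\cdot\nabla$ is a time derivative at fixed $y$, so it produces no boundary terms.

Write $|\Psi|_j=h^{r-1}\sum_{i\le j}h^i|\nabla^i\Psi|$, so that $\fe\asymp e^{2\eta s}h^{-d-2\eta}|\Psi|_m^2$. The Sobolev inequality on balls of radius comparable to $h$ gives
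\begin{equation}\label{Sob}
|\Psi|_{m-d}\lesssim(he^{-s})^\eta\sqrt E\lesssim\sqrt E.
\end{equation}
In a product of derivatives of $\Psi$ of total order at most $m+2$, all factors but one are controlled by \eqref{Sob}.

\begin{lemma}\label{Lem.Garding}
There is $c_0>0$ such that, for each $\varpi\in C_c^\infty(\{Z<Z_4\})$ and each smooth $G:\R^d\to\R^{d+1}$,
\[
\int\varpi^2\,\mathfrak q(G)\ge c_0\int\varpi^2|\nabla G|^2-C_\varpi\int_{\operatorname{supp}\varpi}|G|^2,
\]
where $\mathfrak q(G)=|\nabla G|^2+\sum_{i,j}\langle\pa_jQ_i(\Phi_E)\pa_iG,\pa_jG\rangle$.
\end{lemma}
\begin{proof}
With summation over $1\le i,j\le d$,
\[
\mathfrak q(G)=(\delta_{ij}+\pa_j\mathbf U_{E,i})\,\pa_iG\cdot\pa_jG+\tfrac1\ell\pa_jS_E\,(\pa_iG_0\pa_jG_i+\pa_iG_i\pa_jG_0).
\]
The symmetric matrix $\nabla\mathbf U_E$ has eigenvalues $\pa_ZU_E$ and $U_E/Z$. Two integrations by parts replace $\pa_iG_i\pa_jG_0$ by $\pa_jG_i\pa_iG_0$, with an error at most $C_\varpi\int|\varpi||G||\nabla G|$. The second term is then bounded by $\frac1\ell|\pa_ZS_E||\nabla G|^2$. Now use \eqref{repuls} and Young's inequality.
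\end{proof}

\begin{proposition}\label{Prop.energy}
For every large $m$ there is $K$ with the following property. For each $\eta\in(0,1)$ there is $E_0\in(0,1)$ such that, if $s$ is large and $E\le E_0$, then $S\asymp h^{1-r}$ and
\begin{equation}\label{energy}
\frac{dE}{ds}\le Ce^{2\eta s}\|\Psi\|_{L^2(\BB)}^2+Ce^{-\delta s}E+Ce^{(\eta-\delta)s}\sqrt E.
\end{equation}
\end{proposition}
\begin{proof}
The bound on $S$ follows from \eqref{symbol} and \eqref{Sob}. Put $\Gamma_j=(\pa_s+z\cdot\nabla)\ln W_j+d-2(r-1+j)$. By \eqref{pert},
\begin{align*}
\frac d{ds}\int W_j|\nabla^j\Psi|^2={}&\int\Gamma_jW_j|\nabla^j\Psi|^2+\sum_i\int\big\langle\pa_i(W_jQ_i(\Phi))\nabla^j\Psi,\nabla^j\Psi\big\rangle\\
&-2\int W_j\big\langle[\nabla^j,Q(\Phi)]\Psi+\nabla^j(Q(\Psi)\Phi_b),\nabla^j\Psi\big\rangle\\
&+2\int W_j\big\langle\nabla^j(\cV-\cE),\nabla^j\Psi\big\rangle.
\end{align*}
We sum over $j\le m$. Steps 1--3 treat the first two lines.

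\textbf{Step 1. Derivatives of the factor $e^{K\chi\psi}$.} Up to $O(e^{-rs}E)$, these contribute
\[
K\sum_j\int\chi\,\pa_Z\psi\,W_j\Big\langle\Big(Z+\sum_i\frac{z_i}ZQ_i(\Phi)\Big)\nabla^j\Psi,\nabla^j\Psi\Big\rangle.
\]
The smallest eigenvalue of the matrix is $Z+\mathbf U\cdot z/Z-S/\ell$. By \eqref{outgoing}, \eqref{symbol} and \eqref{Sob}, it is at least $cZ$ for $Z\ge Z_1$. So the sum is at most $-c_1K\int_{Z\ge Z_2}\chi Z^{-r}\fe$, where $c_1>0$ does not depend on $m$ or $K$.

\textbf{Step 2. The other quadratic terms.} These are the remaining terms with $\Phi$ replaced by $\Phi_b$. The exponents in $W_j$ are chosen so that $\Gamma_j-K\chi z\cdot\nabla\psi$ vanishes outside a fixed ball. Hence, by \eqref{symbol}, the integrand is bounded by $C_mh^{-r}\fe$, with $C_m$ independent of $K$ and $\eta$. On $\BB$ we have $h=1$ and $\Phi_b=\Phi_E$. There the integrand equals
\[
W_m\Big(-2m\sum_G\mathfrak q(G)+O(|\nabla^m\Psi|^2)+O_m(|\Psi|_{m-1}|\Psi|_m)\Big).
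\]
Here $G$ runs over the derivatives $\pa_{i_1}\cdots\pa_{i_{m-1}}\Psi$, and the first implied constant is independent of $m$.

Take $\omega\in C_c^\infty(\BB)$ with $0\le\omega\le1$ and $\omega=1$ for $Z\le Z_2$. Split the integrand using $1=\omega^2+(1-\omega^2)$, and apply Lemma \ref{Lem.Garding} with $\varpi=\omega e^{K\psi/2}$ to the first part. For $m$ large, the total is at most
\[
-\int\omega^2W_m|\nabla^m\Psi|^2+C_m\int_{Z\ge Z_2}h^{-r}\fe+Ce^{2\eta s}\|\Psi\|_{H^{m-1}(\BB)}\|\Psi\|_{H^m(\BB)}.
\]

\textbf{Step 3. Absorption.} By \eqref{Sob}, the cubic terms are at most $C\sqrt E\int h^{-r}\fe$. Note that $h^{-r}\lesssim\chi\langle z\rangle^{-r}+e^{-rs}$. Choose $K$ large compared with $C_m$. The negative terms of Steps 1 and 2 then leave
\[
-c\int_{Z\ge Z_2}\chi Z^{-r}\fe-c\,e^{2\eta s}\|\nabla^m\Psi\|_{L^2(\BB)}^2.
\]
Interpolate between $L^2(\BB)$ and $H^m(\BB)$, and choose $E_0$ small. The first two lines are then bounded by $Ce^{2\eta s}\|\Psi\|^2_{L^2(\BB)}+Ce^{-rs}E$.

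\textbf{Step 4. Viscosity and the cut-off error.} In the viscous case put $\fa_0=e^{-\delta_\dis s}h^{\ell(r-1)}$. Since $\ell(r-1)-2=\delta_\dis-r$ and $1\lesssim h\lesssim e^s$,
\begin{equation}\label{visc}
\fa\asymp\fa_0,\qquad\fa_0h^{-2}\lesssim e^{-\delta s},\qquad h^i|\nabla^i\fa|\lesssim\fa_0(1+|\Psi|_i)\quad(i\le m).
\end{equation}
Let $\mathbf V$ be the velocity component of $\Psi$. We have $-\int\cA\mathbf w\cdot\mathbf w\ge\min\{\nu_1,2\nu_1+\nu_2\}\|\nabla\mathbf w\|_{L^2}^2$. Apply this to $\mathbf w=\sqrt{W_j\fa}\,\nabla^j\mathbf V$, using $|\nabla\ln(W_j\fa)|\lesssim h^{-1}$. This gives
\[
\int W_j\fa\,\cA\nabla^j\mathbf V\cdot\nabla^j\mathbf V\le-c\int W_j\fa_0|\nabla^{j+1}\mathbf V|^2+Ce^{-\delta s}E.
\]
By \eqref{Sob} and \eqref{visc}, the commutator satisfies
\[
h^{r-1+j}\big|[\nabla^j,\fa]\cA\mathbf V\big|\lesssim\fa_0h^{-2}\big(h^{r+j}|\nabla^{j+1}\mathbf V|+|\Psi|_j\big).
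\]
By Young's inequality, its contribution is absorbed by the dissipation up to $Ce^{-\delta s}E$. Finally,
\[
h^{r-1+j}\big(|\nabla^j(\fa\cA\mathbf U_b)|+|\nabla^j\cE|\big)\lesssim e^{-\delta s}(1+|\Psi|_j)\mathbf 1_{Z\le e^s/4},
\]
and $\int_{Z\le e^s}h^{-d-2\eta}\,dz\lesssim1$. These terms contribute at most $Ce^{-\delta s}E+Ce^{(\eta-\delta)s}\sqrt E$.
\end{proof}

\subsection{The linearized operator}
On $\BB$, equation \eqref{pert} reads
\[
\pa_s\Psi=\cL\Psi+\cN,\qquad\cL\Psi=-(z\cdot\nabla+r-1)\Psi-Q(\Phi_E)\Psi-Q(\Psi)\Phi_E,\qquad\cN=\cV-Q(\Psi)\Psi.
\]
Let $n=m-2$ and $\cX=H^n(\BB)$. Define $e^{s\cL}$ on $\cX$ by extending the datum to $\R^d$, solving the linear symmetric hyperbolic system there, and restricting to $\BB$. By \eqref{outgoing}, all characteristics leave $\BB$. The $L^2(\BB)$ energy inequality therefore shows that the result does not depend on the extension. So $e^{s\cL}$ is a strongly continuous semigroup on $\cX$, and Duhamel's formula holds for $\Psi|_\BB$.

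\begin{lemma}\label{Lem.linear}
If $m$ is large, there are $\eta\in(0,\delta/4)$, with $\eta<1$, and a finite rank projection $\Pi$ on $\cX$ commuting with $e^{s\cL}$, such that
\[
\|e^{s\cL}(1-\Pi)\|\le Ce^{-2\eta s},\qquad\langle\cL b,b\rangle\ge-\eta|b|^2\quad(b\in\Pi\cX)
\]
for a suitable Euclidean norm on $\Pi\cX$.
\end{lemma}
\begin{proof}
Let $\varpi$ be a radial nonincreasing cut-off, equal to $1$ on $\BB$ and supported in $\{Z<Z_4\}$. Let $\Psi$ solve the linear system on $\R^d$, and differentiate $\int\varpi^2|\nabla^n\Psi|^2$. The term containing $\nabla\varpi$ is nonpositive by \eqref{outgoing}. As in Step 2 above, for large $n$,
\[
\frac d{ds}\int\varpi^2|\nabla^n\Psi|^2\le-2\int\varpi^2|\nabla^n\Psi|^2+C\|\Psi\|^2_{H^{n-1}(\R^d)}.
\]
Using an extension operator bounded on both $H^{n-1}$ and $H^n$, we obtain
\[
\|e^{s\cL}\Psi\|_{H^n(\BB)}\le Ce^{-s}\|\Psi\|_{H^n(\BB)}+Ce^{Cs}\|\Psi\|_{H^{n-1}(\BB)}.
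\]
The embedding $H^n(\BB)\subset H^{n-1}(\BB)$ is compact, so the essential norm of $e^{s\cL}$ is at most $Ce^{-s}$. By \cite[Section V.3]{EN}, the spectrum in $\re\lambda\ge-1/2$ consists of finitely many eigenvalues of finite algebraic multiplicity, and on the complementary invariant subspace the semigroup is $O(e^{-s/2})$. Choose $\eta<\min\{\delta/4,1/8\}$ so that no eigenvalue has $-2\eta\le\re\lambda<0$. Let $\Pi$ be the spectral projection for $\re\lambda\ge0$. The norm on $\Pi\cX$ is obtained from the Jordan form.
\end{proof}

\subsection{Choice of the data}\label{Sub.end}
Fix $m$, $K$, $\eta$ and $E_0$, in this order, as in Proposition \ref{Prop.energy} and Lemma \ref{Lem.linear}. Restrictions of test functions are dense in $\cX$, so there is a linear map $\cJ:\Pi\cX\to C_c^\infty(\R^d)$ with $\Pi\cJ b=b$. Let $s_0$ be large, and let $\Psi_0$ be any smooth compactly supported function whose energy at time $s_0$ is at most $e^{-\eta s_0}$. Consider the data
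\[
\Psi(s_0)=\Psi_0+\cJ(b-\Pi\Psi_0),\qquad b\in\Pi\cX,\quad|b|\le e^{-3\eta s_0/2}.
\]
We show that, for each $\Psi_0$, some $b$ gives a solution as in Theorem \ref{Stab}. This is the meaning of finite codimension in that theorem.

The data satisfy $\Pi\Psi(s_0)=b$, $\|\Psi(s_0)\|_\cX\lesssim e^{-3\eta s_0/2}$ and $E(s_0)\lesssim e^{-\eta s_0}$. Suppose that on some interval $[s_0,s_1]$,
\begin{equation}\label{boot}
E\le E_0,\qquad|\Pi\Psi|\le e^{-3\eta s/2}.
\end{equation}
Then $\|\Psi\|_{H^m(\BB)}\lesssim e^{-\eta s}$, and so $\|\cN\|_\cX\lesssim e^{-2\eta s}+e^{-\delta s}\lesssim e^{-2\eta s}$. Duhamel's formula for $(1-\Pi)\Psi$ gives $\|\Psi\|_\cX\lesssim e^{-3\eta s/2}$. By \eqref{energy}, $dE/ds\lesssim e^{-\eta s}$, and hence $E\lesssim e^{-\eta s_0}\ll E_0$. The solution therefore continues until the second bound in \eqref{boot} becomes an equality. At such a time,
\[
\frac d{ds}\big(e^{3\eta s}|\Pi\Psi|^2\big)\ge\eta-Ce^{-\eta s/2}>0.
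\]
So the exit is transversal, and it is immediate when $|b|=e^{-3\eta s_0/2}$. If every $b$ had a finite exit time, this time would be continuous in $b$. The map sending $e^{3\eta s_0/2}b$ to the exit value of $e^{3\eta s/2}\Pi\Psi$ would then retract the unit ball of $\Pi\cX$ onto its boundary, which is impossible. Hence \eqref{boot} holds for all $s\ge s_0$ for some $b$. (If $\Pi=0$, there is no exit to consider.)

For this $b$, \eqref{Sob} gives $|\Psi|\lesssim h^{1-r+\eta}e^{-\eta s}$. Thus $\Phi\to\Phi_E$ locally uniformly, which is \eqref{asymp}. Finally, $\rho^{1/\ell}\asymp(e^s/h)^{r-1}\gtrsim1$. This proves Theorem \ref{Stab}.\qed

\end{document}
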